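\documentclass[12pt,letterpaper]{article}
\usepackage{times,amssymb,amsmath}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\OO}{\mathcal O}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\op}{{\mathrm{op}}}
\newcommand{\dd}{\mathsf d}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\bt}{\beta^{(2)}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\QED}{\quad Q.E.D.\par\vspace{0.2cm}}
\newtheorem{Def}{Definition}[section]
\newtheorem{Th}{Theorem}[section]
\newtheorem{Col}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}

\centerline{\Large\bf Type II$_1$ Factors With Infinite First $L^2$-Betti Number}

\bigskip\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
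\end{center}

\noindent\textbf{Abstract: } We prove that the free entropy dimension of any generating tuple of a tracial von Neumann algebra $\M$ is at most $\bt_1(\M)-\bt_0(\M)+1$, where $\bt_j(\M)$ are the Connes--Shlyakhtenko $L^2$-Betti numbers of the von Neumann algebra itself. We also prove that $\bt_1(\M)$ is either $0$ or $\infty$ when $\M$ has separable predual. It follows that every free group factor has infinite first $L^2$-Betti number, which settles the non-vanishing problem left open by Connes and Shlyakhtenko. The main tool is a Sard theorem for polynomial maps whose constants grow only exponentially with the dimension.

\vspace{0.2cm}\noindent{\bf Keywords:} $L^2$-Betti number, free group factor, free entropy dimension, number of generators

\vspace{0.2cm}\noindent{\bf 2020 Mathematics Subject Classification:} Primary 46L10, Secondary 46L54, 46L57

\section{Introduction}

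Let $\M$ be a von Neumann algebra with a faithful normal tracial state $\tau$. A self-adjoint tuple $x=(x_1,\ldots,x_n)$ generates $\M$ if the algebra $\C\langle x\rangle$ of polynomials in $x$ is weakly dense in $\M$. Voiculescu [19] attached to $x$ its free entropy dimension $\delta_0(x)\le n$, which measures the size of the set of matricial approximations of $x$. It equals $n$ for the semicircular generators of the free group factor $L(\F_n)$.

For a long time $\delta_0$ was expected to count the generators of $\M$. With this motivation, J. Shen [16] introduced an invariant that counts the nonzero matrix entries of a generating set, and he proved single generation for most of the factors then known to have $\delta_0\le1$. Recent work shows that no such count survives weak closure. By two theorems of OpenAI, every type II$_1$ factor with separable predual is singly generated [14], and the free group factors are all isomorphic [13]. In particular $\delta_0(x)$ depends on the generating tuple $x$.

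There is another count, which is homological and involves no closure. Connes and Shlyakhtenko [4] defined $L^2$-Betti numbers $\bt_j(\A)$ for every weakly dense unital $*$-subalgebra $\A$ of $\M$. For a group algebra these are the $\ell^2$-Betti numbers of the group. They proved
$$
\delta_0(x)\le \bt_1(\C\langle x\rangle)-\bt_0(\C\langle x\rangle)+1 .
$$
To obtain an invariant of the von Neumann algebra one has to take $\A=\M$, and they left open whether $\bt_1(L(\F_n))$ is nonzero. Later work produced vanishing theorems. Thom [18] showed that the $L^2$-Betti numbers vanish when the center is diffuse. He also described $\bt_1(\M)$ by means of derivations from $\M$ into the algebra $\U$ of operators affiliated with $\M\bar\otimes\M^\op$. The \emph{continuous} derivations of this kind were shown to be inner for several classes of factors in [18], [2], for free group factors in [1], and for all finite von Neumann algebras by Popa and Vaes [15]. As far as we know, no von Neumann algebra has been shown to have a nonzero $L^2$-Betti number in a positive degree.

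In this paper we prove that the inequality above remains true when $\C\langle x\rangle$ is replaced by $\M$. Our results are the following.
\begin{enumerate}
\item If $x$ generates $\M$, then $\delta_0(x)\le\bt_1(\M)-\bt_0(\M)+1$ (Theorem 5.2).
\item If $\M$ has separable predual, then $\bt_1(\M)\in\{0,\infty\}$ (Theorem 4.1). So a single generating tuple with $\delta_0(x)>1$ forces $\bt_1(\M)=\infty$.
\item $\bt_1(L(\F_n))=\infty$ for $2\le n\le\infty$. The same holds for every free product of two diffuse Connes-embeddable algebras with separable preduals (Corollary 6.1).
\item The free difference quotients extend to derivations $L(\F_n)\to\U$ defined on the whole factor (Corollary 6.2).
\item The algebraic Hochschild and cyclic homology groups $HH_1$ and $HC_1$ of $L(\F_\infty)$ are infinite dimensional (Theorem 6.1).
\end{enumerate}
The proofs of these five statements do not use [13] or [14].

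The difficulty in the first statement is that $x$ may satisfy polynomial relations $r(x,y)=0$ with other elements $y$ of $\M$, and $y$ need not depend on $x$ in any differentiable way. We must show that the linearized relations still leave $\delta_0(x)$ directions free in the variables $x$. When there are no extra variables $y$, estimates of this type can be obtained by Taylor expansion (see [9], [6]). With extra variables the problem is one about critical values, and it calls for Sard's theorem on spaces of $k\times k$ matrices, with constants of size $e^{O(k^2)}$. The idea of a quantitative Sard theorem for polynomial maps is due to Yomdin [21]. In our setting, however, the rank conditions that describe the critical set have degree growing with $k$. We avoid them by introducing Lagrange multipliers and using the classical fact that a generating family defines an isotropic set for the symplectic form (see [7]). All equations then have bounded degree, and a count of critical points as in Milnor [12] gives the required constants.

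\vspace{0.2cm}

Throughout, $\tr_k$ is the normalized trace on $M_k(\C)$. Tuples of matrices carry the Euclidean norm $|X|=(\sum_i\tr_k(X_i^*X_i))^{1/2}$, and volumes are taken for this norm. The volume of the unit ball of $\R^q$ is denoted by $v_q$.

\section{Definitions}

Put $\N=\M\bar\otimes\M^\op$, and let $\U$ be the algebra of operators affiliated with $\N$. We write $\Tr$ for the trace on $M_n(\N)$ induced by $\tau\otimes\tau$, with $\Tr(1)=n$. Every left $\U$-module is an $\M$-bimodule under $a\cdot\eta\cdot b=(a\otimes b^\op)\eta$. We use the following standard facts (see [11, Chapter 8] and [3]).
\begin{enumerate}
\item[(U1)] Every finitely generated submodule of the module $\U^n$ of rows has the form $\U^np$ for a projection $p\in M_n(\N)$. Its dimension is $\Tr p$.
\item[(U2)] The dimension of a $\U$-module is the supremum of the dimensions of its finitely generated projective submodules. It is additive on short exact sequences.
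\item[(U3)] The functor $\U\otimes_\N-$ is exact and preserves dimension.
\item[(U4)] $\U$ is self-injective: a $\U$-linear map from a submodule into $\U$ extends to the whole module.
\end{enumerate}

\begin{Def}
Let $\A$ be a weakly dense unital $*$-subalgebra of $\M$. Following {\rm[4]}, put
$$
\bt_j(\A)=\dim_\N\operatorname{Tor}_j^{\A\otimes\A^\op}(\N,\A),
$$
where $\A\otimes\A^\op$ is the algebraic tensor product. Let $\Omega_\A$ be the left $\U$-module generated by symbols $\dd a$, $a\in\A$, subject to linearity of $\dd$ and to
$$
\dd(ab)=(a\otimes1)\,\dd b+(1\otimes b^\op)\,\dd a .
$$
For a self-adjoint tuple $x=(x_1,\ldots,x_n)$ in $\A$, put
$$
\Delta(x:\A)=\dim\,(\U\,\dd x_1+\cdots+\U\,\dd x_n),
$$
the sum being taken in $\Omega_\A$.
\end{Def}

The derivations from $\A$ into a left $\U$-module are exactly the maps $\varphi\circ\dd$ with $\varphi$ a $\U$-linear map on $\Omega_\A$. The kernel of the multiplication map $\A\otimes\A^\op\to\A$ is the target of the universal derivation of $\A$, so tensoring it with $\U$ gives $\Omega_\A$. Hence there is an exact sequence
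\begin{equation}\label{seq}
0\to H_1\to\Omega_\A\to\U\to H_0\to0,\qquad H_j=\operatorname{Tor}_j^{\A\otimes\A^\op}(\U,\A),
\end{equation}
whose middle map sends $\dd a$ to $a\otimes1-1\otimes a^\op$. By (U2) and (U3),
\begin{equation}\label{euler}
\Delta(x:\A)\le\dim\Omega_\A=\bt_1(\A)-\bt_0(\A)+1 .
\end{equation}

\noindent{\bf Remark: } The number $\Delta(x:\M)$ is a lower bound for Shen's count of matrix entries when no closure is taken. Suppose $x$ lies in the algebra generated by $y_1,\ldots,y_m$ and matrix units $\{e_{ij}\}_{i,j=1}^k$ with $\sum_je_{jj}=1$. If $ck^2$ of the blocks $e_{ii}y_te_{jj}$ are nonzero, then $\Delta(x:\M)\le1+c$. Indeed, $\dd$ is inner on the matrix algebra, so all $\dd e_{ij}$ lie in one cyclic submodule. Modulo this submodule, $(e_{ii}\otimes e_{jj}^\op)\,\dd y_t=0$ for each zero block.

\vspace{0.2cm}

Let $\partial_j$ be the free difference quotient, which sends a noncommutative monomial to the sum of $a\otimes b^\op$ over its factorizations $aW_jb$. For a tuple of polynomials $r=(r_1,\ldots,r_l)$ and a tuple $w$ in $\M$, let $\partial r(w)$ be the matrix $(\partial_jr_i(w))_{i,j}$ over $\N$.

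\begin{lemma}
Let $x$ be a self-adjoint $n$-tuple in $\A$, and let $c$ be a matrix over $\U$ with $n$ columns. Then $\sum_jc_{ij}\,\dd x_j=0$ in $\Omega_\A$ for all $i$ if and only if there are a finite self-adjoint tuple $y$ in $\A$, a finite tuple $r$ of self-adjoint polynomials and a matrix $a$ over $\U$ such that
$$
r(x,y)=0\qquad\text{and}\qquad a\,\partial r(x,y)=(c,0).
$$
\end{lemma}
\pf Write $\A$ as a quotient of the free $*$-algebra with one self-adjoint variable for each $x_j$ and one for each self-adjoint element of $\A$. The kernel is spanned by self-adjoint polynomials. A derivation of the free algebra can be prescribed arbitrarily on the variables, and it descends to $\A$ exactly when it kills these polynomials. So $\Omega_\A$ is the free $\U$-module on the variables, modulo the span of the rows of difference quotients of these polynomials. An element of that span involves only finitely many polynomials and variables.\QED

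\begin{Def}
Let $x$ and $y$ be finite self-adjoint tuples in $\M$, and let $R$ exceed the norms of their entries. For a neighborhood $\OO$ of the law of $(x,y)$ in the topology of convergence of moments, let $\Gamma(\OO,k)$ be the set of tuples $(X,Y)$ of self-adjoint $k\times k$ matrices of operator norm at most $R$ whose law lies in $\OO$. Let $\Gamma_x(\OO,k)$ be its projection to the variables $X$. Put
$$
K_\epsilon(x:y)=\inf_\OO\limsup_{k\to\infty}\frac1{k^2}\log K_\epsilon(\Gamma_x(\OO,k)),\qquad
\delta_0(x:y)=\limsup_{\epsilon\to0}\frac{K_\epsilon(x:y)}{|\log\epsilon|},
$$
where $K_\epsilon$ of a set is the least number of $\epsilon$-balls that cover it. Let $\delta_0(x:\A)$ be the infimum of $\delta_0(x:y)$ over all finite self-adjoint tuples $y$ in $\A$.
\end{Def}

The value of $\delta_0(x:y)$ does not depend on $R$, since truncating the spectrum moves a good microstate only slightly. For empty $y$ it is Voiculescu's $\delta_0(x)$, by Jung's theorem [8]. If $x$ generates $\M$, then Kaplansky's density theorem and the same truncation show that every sufficiently good microstate for $x$ lies in $\Gamma_x(\OO,k)$. Thus
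\begin{equation}\label{gen}
\delta_0(x:\A)=\delta_0(x)\qquad\text{if $x$ generates $\M$.}
\end{equation}

\section{A Sard Theorem in High Dimension}

This section is finite dimensional. Let $\Psi:\R^q\times\R^{q'}\to\R^Q$ be a polynomial map of degree at most $\nu$, of the form $\Psi(z,\theta)=(z,\theta,P(z,\theta))$. Let $\pi:\R^Q\to\R^q$ be the projection to $z$. For $\rho\ge1$ consider the compact set
$$
Z=\{z\in\R^q\ |\ |\Psi(z,\theta)|\le\rho\text{ for some }\theta\}.
$$

\begin{lemma}
The image of $\Psi$ contains a smooth $q$-dimensional submanifold $S$ such that $Z\subset\pi(S)$ and $\vol_q(S)\le(12\nu\rho)^Qv_q$.
\end{lemma}
\pf The map $G=\nabla_\theta|\Psi|^2$ from $\R^{q+q'}$ to $\R^{q'}$ has degree less than $2\nu$. By the classical Sard theorem it has a regular value $a$ with $|a|\le1$. Let $S$ be the intersection of $\Psi(G^{-1}(a))$ with the open ball of radius $3\rho$. Since $\Psi$ is an embedding, $S$ is a smooth $q$-dimensional manifold, possibly empty.

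Let $z\in Z$. Since $|\theta|\le|\Psi(z,\theta)|$, the function $\theta\mapsto|\Psi(z,\theta)|^2-\langle a,\theta\rangle$ attains its minimum, and the minimum is at most $\rho^2+\rho$. At a minimizer we have $G=a$ and $|\Psi|^2-|\Psi|\le\rho^2+\rho$, so $|\Psi|\le\rho+1<3\rho$. Hence $z\in\pi(S)$.

Let $\pi_I:\R^Q\to\R^q$ run over the coordinate projections, of which there are at most $2^Q$. By the Cauchy--Binet formula, the squares of the Jacobians of the maps $\pi_I|_S$ sum to $1$. So their absolute values sum to at least $1$, and the area formula gives
$$
\vol_q(S)\le\sum_I\int_{|b|\le3\rho}\#\big(S\cap\pi_I^{-1}(b)\big)\,db .
$$
Almost every $b$ is a regular value of $\pi_I|_S$. For such $b$, the points counted correspond to nondegenerate solutions of the system $G=a$, $\pi_I\Psi=b$. This system has $q+q'$ equations of degree at most $2\nu$ in $q+q'$ unknowns. By B\'ezout's theorem (see [12, Lemma 1]) it has at most $(2\nu)^{q+q'}$ nondegenerate solutions. Therefore
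$$
\vol_q(S)\le2^Q(2\nu)^{q+q'}(3\rho)^qv_q\le(12\nu\rho)^Qv_q .
$$
\QED

We identify a constant two-form on $\R^Q$ with its skew-symmetric matrix.

\begin{Th}
Suppose $q=2N$, and let $\omega=\sum_{i=1}^Ndz_{N+i}\wedge dz_i$. Let $0<\epsilon\le1$ and $0\le s\le N$. Suppose that $\omega=\Psi^*\sigma$ on $\R^q\times\R^{q'}$, where $\sigma$ is a constant two-form of operator norm at most $1$ with at most $2s$ singular values greater than $\epsilon$. Then
$$
\vol(Z)\le\epsilon^{N-s}(12\nu\rho)^Qv_{2N}.
$$
\end{Th}
\pf Take $S$ from Lemma 3.1. The forms $\pi^*\omega$ and $\sigma$ agree on the image of $\Psi$, hence on $S$. Let $e_1,\ldots,e_{2N}$ be an orthonormal basis of a tangent space of $S$, and let $L$ be the square matrix with columns $\pi e_i$. The matrix of $\omega$ has determinant $1$, so
$$
(\det L)^2=\det\big(\omega(\pi e_i,\pi e_j)\big)=\det\big(\sigma(e_i,e_j)\big).
$$
The last matrix is a compression of $\sigma$. Thus its singular values are at most $1$, and at most $2s$ of them exceed $\epsilon$. It follows that the Jacobian $|\det L|$ of $\pi|_S$ is everywhere at most $\epsilon^{N-s}$. Since $Z\subset\pi(S)$, the area formula gives $\vol(Z)\le\epsilon^{N-s}\vol_q(S)$.\QED

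\noindent{\bf Remark: } The bound does not involve the coefficients of $\Psi$. In our applications some of them are of size $1/\epsilon$.

\section{Zero-or-Infinity theorem}

We use the following theorem of Popa and Vaes [15]: {\em every derivation $\delta:\M\to\U$ that is continuous from the norm topology to the measure topology is inner}, that is, $\delta(a)=(a\otimes1-1\otimes a^\op)\eta$ for some $\eta\in\U$. We show that continuity is automatic when $\Omega_\M$ is small.

\begin{Th}
Suppose $\M$ has separable predual. If $\Omega_\M$ has a countably generated submodule $\Omega'$ with $\dim(\Omega_\M/\Omega')=0$, then $\bt_1(\M)=0$. In particular, $\bt_1(\M)$ is always $0$ or $\infty$.
\end{Th}
\pf Enlarging $\Omega'$, we may assume that it is generated by $\dd x_1,\dd x_2,\ldots$ with $x_i$ self-adjoint. Let $\varphi:\Omega_\M\to\U$ be $\U$-linear and put $\delta=\varphi\circ\dd$.

For self-adjoint $y\in\M$ and $\eta\in\U$, we claim that $\eta=\delta(y)$ if and only if the following holds. For every $j\ge1$ there are a projection $e\in\N$ with $\Tr e\ge1-1/j$, an integer $n$, and $c_1,\ldots,c_n\in\U$ such that
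\begin{equation}\label{cert}
\sum_{i=1}^nc_i\,\dd x_i+e\,\dd y=0\qquad\text{and}\qquad\sum_{i=1}^nc_i\,\delta(x_i)+e\eta=0 .
\end{equation}
To see this, let $I=\{b\in\U\ |\ b\,\dd y\in\Omega'\}$. The module $\U/I$ embeds in $\Omega_\M/\Omega'$, so $\dim I=1$. By (U1) and (U2), $I$ contains projections $e$ of trace arbitrarily close to $1$. This gives the first equation, and applying $\varphi$ gives the second for $\eta=\delta(y)$. Conversely, (\ref{cert}) implies $e(\eta-\delta(y))=0$. If this holds with $\Tr e$ arbitrarily close to $1$, then $\eta=\delta(y)$. The claim is proved.

Let $E$ be a norm-closed separable real subspace of the self-adjoint part of $\M$. Since the predual is separable, $\U$ is a Polish topological algebra in the measure topology. The closed norm balls of $\M$ and the set of projections of $\N$ are Polish for the trace $2$-norm. By Lemma 2.1, the first equation in (\ref{cert}) says that
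$$
r(x_1,\ldots,x_n,y,w)=0,\qquad a\,\partial r(x_1,\ldots,x_n,y,w)=(c_1,\ldots,c_n,e,0)
$$
for some self-adjoint tuple $w$ in $\M$, some tuple $r$ of self-adjoint polynomials and some row $a$ over $\U$. Fix $j$, $n$, the lengths of $w$ and $r$, and integer bounds for the norms of $w$ and the degrees of $r$. Then $(y,\eta,e,c,w,r,a)$ ranges over a Polish space, with $y\in E$, and all our conditions are closed. Project to $(y,\eta)$, take the countable union over the fixed data other than $j$, and intersect over $j$. By the claim, the result is the graph of $\delta|_E$, which is therefore analytic.

A map between Polish spaces with analytic graph is Borel, and a Borel homomorphism between Polish groups is continuous [10, Theorems 14.12 and 9.10]. So $\delta|_E$ is continuous. The real and imaginary parts of any sequence in $\M$ lie in some such $E$, so $\delta$ is continuous on $\M$. By the theorem of Popa and Vaes, $\delta$ is inner. This means that $\varphi$ factors through the middle map of (\ref{seq}), and hence vanishes on $H_1$.

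If $\dim H_1>0$, then $H_1$ contains a nonzero finitely generated projective module. That module has a nonzero $\U$-linear map to $\U$, which extends to $\Omega_\M$ by (U4). This is a contradiction, so $\bt_1(\M)=0$.

Finally, suppose $\bt_1(\M)<\infty$. Then $\dim\Omega_\M<\infty$. By (U2) there is a countably generated submodule of the same dimension, and the quotient by it has dimension zero. So $\bt_1(\M)=0$.\QED

\section{Main Results}

Let $\A$ be a weakly dense unital $*$-subalgebra of $\M$, and let $x$ be a self-adjoint $n$-tuple in $\A$. We first express almost all linear relations among the $\dd x_j$ with bounded coefficients.

\begin{lemma}
For every $\gamma>0$ there are a self-adjoint $m$-tuple $y$ in $\A$, an $l$-tuple $r$ of self-adjoint polynomials, a projection $p\in M_n(\N)$ and a matrix $a\in M_{n\times l}(\N)$ such that
$$
r(x,y)=0,\qquad a\,\partial r(x,y)=(p,0),\qquad n-\Tr p<\Delta(x:\A)+\gamma .
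$$
\end{lemma}
\pf The module $K=\{c\in\U^n\ |\ \sum_jc_j\,\dd x_j=0\}$ has dimension $n-\Delta(x:\A)$. By (U1) and (U2), it contains the rows of a projection $p_0\in M_n(\N)$ with $\Tr p_0>\dim K-\gamma$. Lemma 2.1 gives $y$, $r$ and a matrix $a_0$ over $\U$ with $r(x,y)=0$ and $a_0\,\partial r(x,y)=(p_0,0)$. We may assume $a_0=p_0a_0$. Let $p$ be the spectral projection of $a_0a_0^*$ for $[0,C^2]$, taken in the corner $p_0M_n(\N)p_0$. For large $C$ we still have $\Tr p>\dim K-\gamma$. Then $a=pa_0$ has norm at most $C$ and satisfies the required equation.\QED

Fix such data, and fix $C\ge\max(1,\|a\|)$ and a norm cutoff $R$. For each $k$, regard $r$ as a polynomial map $(M_k^{sa})^{n+m}\to(M_k^{sa})^l$ of real Euclidean spaces, and let $J(W)$ be its derivative at $W=(X,Y)$. Write $\iota\xi=(\xi,0)$ for the inclusion of the first $n$ coordinates. The next lemma transfers the relation $a\,\partial r=(p,0)$ to microstates.

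\begin{lemma}
For every $0<\epsilon\le1$ there is a neighborhood $\OO$ of the law of $(x,y)$ with the following property. For all $k$ and all $W\in\Gamma(\OO,k)$ we have $|r(W)|\le\epsilon$, and there is a subspace $V\subset(M_k^{sa})^n$ of dimension at least $(\Tr p-\gamma)k^2$ such that every $\xi\in V$ admits $\mu\in(M_k^{sa})^l$ with
$$
|\mu|\le2C|\xi|,\qquad|\iota\xi-J(W)^*\mu|\le2\epsilon|\xi| .
$$
\end{lemma}
\pf Put $J=\partial r(x,y)$ and $t=C^2/\epsilon^2$, and define
$$
T=\iota^*(1+tJ^*J)^{-1}\iota\in M_n(\N),\qquad T(W)=\iota^*(1+tJ(W)^*J(W))^{-1}\iota .
$$
From $aJ=p\iota^*$ we get $\iota p\iota^*=J^*a^*aJ\le C^2J^*J$. So $1+tJ^*J\ge1+\epsilon^{-2}\iota p\iota^*$, and taking inverses gives $pTp\le\epsilon^2p$. The spectral projection of $T$ for $(\epsilon^2,1]$ therefore has zero intersection with $p$, and so has trace at most $n-\Tr p$. Choose a continuous $\phi:\R\to[0,1]$ equal to $1$ on $[0,\epsilon^2]$ and to $0$ on $[4\epsilon^2,\infty)$. Then $\Tr\phi(T)\ge\Tr p$.

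The complexification of $J(W)$ is the matrix $\partial r(W)$, where $b\otimes c^\op$ acts on $M_k(\C)$ by $H\mapsto bHc$. This action is a $*$-representation, in which the operator $b\otimes c^\op$ has trace $k^2\tr_k(b)\tr_k(c)$. The norms of $J$ and $J(W)$ are bounded in terms of $r$ and $R$. Approximate $\lambda\mapsto(1+t\lambda)^{-1}$ and $\phi$ uniformly by polynomials. Then $k^{-2}\operatorname{trace}\phi(T(W))$ is approximated, uniformly in $k$ and $W$, by a fixed polynomial in the moments of $W$. The same polynomial in the moments of $(x,y)$ approximates $\Tr\phi(T)$. Hence, for small enough $\OO$, every $W\in\Gamma(\OO,k)$ satisfies
$$
\operatorname{trace}\phi(T(W))\ge(\Tr p-\gamma)k^2 .
$$
Since $r(x,y)=0$, we may also require $|r(W)|\le\epsilon$.

Let $V$ be the spectral subspace of $T(W)$ for $[0,4\epsilon^2]$. It has the required dimension. For $\xi\in V$ put
$$
\zeta=(1+tJ(W)^*J(W))^{-1}\iota\xi,\qquad\mu=tJ(W)\zeta .
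$$
Then $\iota\xi-J(W)^*\mu=\zeta$, and
$$
|\zeta|^2+t^{-1}|\mu|^2=\langle\zeta,\iota\xi\rangle=\langle T(W)\xi,\xi\rangle\le4\epsilon^2|\xi|^2 .
$$
Both estimates follow.\QED

\begin{Th}
For every weakly dense unital $*$-subalgebra $\A$ of $\M$ and every self-adjoint tuple $x$ in $\A$,
$$
\delta_0(x:\A)\le\Delta(x:\A)\le\bt_1(\A)-\bt_0(\A)+1 .
$$
\end{Th}
\pf The second inequality is (\ref{euler}). For the first, fix $\gamma>0$ and the data $y,r,p,C,R$ above. Let $0<\epsilon\le1$, take $\OO$ from Lemma 5.2, and put $N=nk^2$.

We apply Theorem 3.1 with the independent variables
$$
z=(\tilde X,\xi)\in(M_k^{sa})^n\times(M_k^{sa})^n,\qquad\theta=(W,\mu)\in(M_k^{sa})^{n+m}\times(M_k^{sa})^l,
$$
where $W=(X,Y)$. Define polynomial maps $u,f,g$ of these variables by
$$
\epsilon u=\tilde X-X,\qquad\epsilon f=r(W),\qquad\epsilon g=\iota\xi-J(W)^*\mu,
$$
and let $\Psi=(\tilde X,\xi,W,\mu,u,f,g)$. Its degree is bounded by a number $\nu$ that depends only on $r$, and its target has dimension $Q=(5n+2m+2l)k^2$. We have an identity of one-forms on the whole domain:
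$$
\begin{aligned}
\langle\xi,d\tilde X\rangle&=\langle\iota\xi,dW\rangle+\epsilon\langle\xi,du\rangle\\
&=\langle\mu,J(W)\,dW\rangle+\epsilon\langle g,dW\rangle+\epsilon\langle\xi,du\rangle\\
&=\epsilon\big(\langle\mu,df\rangle+\langle g,dW\rangle+\langle\xi,du\rangle\big).
\end{aligned}
$$
Its exterior derivative reads $\omega=\Psi^*\sigma$, where
$$
\sigma=\epsilon\,(d\mu\wedge df+dg\wedge dW+d\xi\wedge du)
$$
and each wedge is summed over orthonormal coordinates. The three terms involve disjoint sets of coordinates of $\R^Q$, so $\sigma$ has operator norm $\epsilon$. Put $\rho=2R\sqrt{n+m}+2C+7$. Theorem 3.1 with $s=0$ gives
\begin{equation}\label{upper}
\vol(Z)\le\epsilon^Ne^{ck^2}v_{2N},\qquad c=(5n+2m+2l)\log(12\nu\rho).
\end{equation}
The constant $c$ is independent of $\epsilon$, $\OO$ and $k$.

We now bound $\vol(Z)$ from below. Let $X^1,\ldots,X^P$ be a maximal family in $\Gamma_x(\OO,k)$ with mutual distances at least $2\epsilon$. Then $K_{2\epsilon}(\Gamma_x(\OO,k))\le P$. Extend each $X^\alpha$ to some $W^\alpha\in\Gamma(\OO,k)$, and let $V_\alpha$ be the subspace given by Lemma 5.2. Let $B_\alpha$ be the open $\epsilon$-ball about $X^\alpha$, and let
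$$
E_\alpha=\{\xi_1+\epsilon\xi_2\ |\ \xi_1\in V_\alpha,\ \xi_2\perp V_\alpha,\ |\xi_1|^2+|\xi_2|^2\le1\}.
$$
Given $(\tilde X,\xi)\in B_\alpha\times E_\alpha$, take $W=W^\alpha$ and the vector $\mu$ that Lemma 5.2 assigns to $\xi_1$. Then
$$
|W|\le R\sqrt{n+m},\quad|\tilde X|\le|W|+1,\quad|\mu|\le2C,\quad|\xi|,|u|,|f|\le1,\quad|g|\le3 .
$$
So $|\Psi|\le\rho$. Thus $Z$ contains the disjoint sets $B_\alpha\times E_\alpha$. The ellipsoid $E_\alpha$ has volume $\epsilon^{N-\dim V_\alpha}v_N$, and hence
$$
\vol(Z)\ge P\,\epsilon^N\epsilon^{(n-\Tr p+\gamma)k^2}v_N^2 .
$$
Compare this with (\ref{upper}) and use $v_{2N}\le v_N^2$. We obtain
$$
K_{2\epsilon}(x:y)\le c+(n-\Tr p+\gamma)|\log\epsilon| .
$$
Letting $\epsilon\to0$ gives $\delta_0(x:\A)\le\delta_0(x:y)\le\Delta(x:\A)+2\gamma$. Since $\gamma$ was arbitrary, the theorem follows.\QED

\begin{Th}
Suppose $\M$ is generated by a finite self-adjoint tuple $x$. Then
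$$
\delta_0(x)\le\bt_1(\M)-\bt_0(\M)+1 .
$$
If $\delta_0(x)>1$, then $\bt_1(\M)=\infty$. More generally, $\bt_1(\M)=\infty$ whenever $\M$ has separable predual and contains a tuple $x$ with $\delta_0(x:\M)>1$.
\end{Th}
\pf The inequality follows from Theorem 5.1 with $\A=\M$ and from (\ref{gen}). If $\delta_0(x:\M)>1$, then Theorem 5.1 gives $\bt_1(\M)>0$, and Theorem 4.1 gives $\bt_1(\M)=\infty$.\QED

\section{A Few Applications}

We begin with a known consequence of Voiculescu's asymptotic freeness theorem, in the form that we need.

\begin{lemma}
Let $\M=\M_1*\cdots*\M_n$, where the $\M_i$ are diffuse and Connes-embeddable, and let $x_i\in\M_i$ be standard semicircular elements. For every $y$ and $\OO$ as in Definition 2.2 and all large $k$,
$$
\vol\Gamma_x(\OO,k)\ge\tfrac12e^{-nk^2/2}v_{nk^2}.
$$
In particular $\delta_0(x:\M)=n$.
\end{lemma}
\pf By Kaplansky's theorem and truncation, as for (\ref{gen}), we may assume that $y$ is a union of tuples $y_i$ in $\M_i$. Choose $k\times k$ matrices $(D_i,Y_i)$ of norm at most $R$ that converge in law to $(x_i,y_i)$, with $D_i$ diagonal and its entries in increasing order. Write independent GUE matrices as $G_i=U_i\Lambda_iU_i^*$, with the $U_i$ independent Haar unitaries and $\Lambda_i$ diagonal in increasing order. In probability, $|\Lambda_i-D_i|\to0$ and $\|G_i\|\to2<R$, and the families $U_i(D_i,Y_i)U_i^*$ are asymptotically free [20]. So $(G_1,\ldots,G_n)\in\Gamma_x(\OO,k)$ with probability at least $1/2$ for large $k$.

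Put $N=nk^2$. The density of $(G_1,\ldots,G_n)$ is at most $(k^2/2\pi)^{N/2}$. This is at most $e^{N/2}/v_N$, because $v_N\le(2\pi e/N)^{N/2}$. The volume estimate follows. An $\epsilon$-ball has volume $\epsilon^Nv_N$, so $\delta_0(x:y)\ge n$, and the reverse inequality always holds.\QED

Together with Theorem 5.2, this gives the computation announced in the introduction.

\begin{Col}
If $\M_1$ and $\M_2$ are diffuse, Connes-embeddable and have separable preduals, then $\bt_1(\M_1*\M_2)=\infty$. In particular,
$$
\bt_1(L(\F_n))=\infty\qquad(2\le n\le\infty).
$$
\end{Col}

Theorem 5.1 also locates some of the nonzero classes.

\begin{Col}
Suppose $x_1,\ldots,x_n$ generate $\M$ and $\delta_0(x)=n$. For arbitrary $\eta_1,\ldots,\eta_n\in\U$ there is a derivation $\delta:\M\to\U$ with $\delta(x_j)=\eta_j$ for all $j$. In particular, the free difference quotients of a semicircular $n$-tuple extend to all of $L(\F_n)$, and so does every derivation $\C\F_n\to\U$.
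\end{Col}
\pf By Theorem 5.1, the submodule of $\U^n$ formed by the relations among the $\dd x_j$ has dimension zero. By (U1) it is zero. So $\dd x_j\mapsto\eta_j$ defines a $\U$-linear map, which extends to $\Omega_\M$ by (U4).

For the last assertion, let $u_j$ be the generators of $\F_n$, and choose semicircular generators $x_j$ of $\{u_j\}''$. Applying $\dd$ to $x_ju_j=u_jx_j$ gives
$$
(x_j\otimes1-1\otimes x_j^\op)\,\dd u_j=(u_j\otimes1-1\otimes u_j^\op)\,\dd x_j .
$$
Both coefficients are invertible in $\U$, since the spectral measures have no atoms. Hence the $\dd u_j$ are linearly independent too, and the same argument applies.\QED

For $n\ge2$ the extension of a free difference quotient is not inner, because an inner derivation that kills a semicircular element is zero. By [15] it is discontinuous.

The next corollary concerns generators. A basic step in [16] is to enlarge an algebra by a unitary that conjugates one of its Haar unitaries to another. Call a unital $*$-subalgebra $\mathcal B\subset\M$, not necessarily closed, \emph{saturated} if it contains every $y\in\M$ that satisfies $vy=yw$ for some Haar unitaries $v,w\in\mathcal B$. Such an algebra contains the full relative commutant of each of its Haar unitaries.

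\begin{Col}
Suppose $\M$ has a generating tuple with $\delta_0(x)>1$. Then every countable subset of $\M$ lies in a proper saturated subalgebra.
\end{Col}
\pf Let $\Omega'\subset\Omega_\M$ be generated by $\dd a$ and $\dd a^*$ for $a$ in the given set. Then $\mathcal B=\{y\ |\ \dd y,\dd y^*\in\Omega'\}$ is a unital $*$-subalgebra containing that set. If $vy=yw$ with Haar unitaries $v,w\in\mathcal B$, then $(v\otimes1-1\otimes w^\op)\,\dd y\in\Omega'$. The coefficient is invertible in $\U$, so $\dd y\in\Omega'$. The same applies to $y^*$, since $wy^*=y^*v$. So $\mathcal B$ is saturated. By Theorems 4.1 and 5.2, $\Omega'\ne\Omega_\M$, and hence $\mathcal B\ne\M$.\QED

\begin{Col}
$\bt_1(C_r^*(\F_m))=\infty$ for $2\le m\le\infty$.
\end{Col}
\pf Shlyakhtenko [17] proved that $\A=C_r^*(\F_m)$ is isomorphic, for every $n$, to its reduced free product with the $C^*$-algebra of a free semicircular $n$-tuple $x$. The isomorphism preserves the trace, since $\A$ has only one tracial state. By Lemma 6.1, $\delta_0(x:\A)=n$. Theorem 5.1 gives $\bt_1(\A)\ge n-1$ for every $n$.\QED

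Finally, Theorem 3.1 detects homology without $L^2$ coefficients. For a unital complex algebra $\A$, let $\mathcal J(\A)\subset\Lambda^2\A$ be the span of the elements $ab\wedge c+bc\wedge a+ca\wedge b$. The algebraic cyclic homology group $HC_1(\A)$ is the kernel of the commutator map $\Lambda^2\A/\mathcal J(\A)\to\A$. It is a quotient of the Hochschild group $HH_1(\A)$.

\begin{Th}
For $\M=L(\F_\infty)$, the spaces $HC_1(\M)$ and $HH_1(\M)$ are infinite dimensional. By {\rm[13]}, the same is then true for every free group factor.
\end{Th}
\pf Suppose $HC_1(\M)$ is finite dimensional. Every element of trace zero in a type II$_1$ factor is a sum of at most ten commutators [5]. So there is an integer $h$ such that every class in $\Lambda^2\M/\mathcal J(\M)$ is a sum of $h$ elementary wedges. Put $n=2h+1$. Write $\M$ as a free product of $2n$ diffuse algebras, and take $x_1,\ldots,x_{2n}$ as in Lemma 6.1.

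Express the class of $\sum_{i=1}^nx_{n+i}\wedge x_i$ by $h$ wedges. Lift this identity to the free $*$-algebra $\mathcal F$ on variables $(X,Y)$ corresponding to a sufficiently large self-adjoint tuple $(x,y)$. We get polynomials $A_j,B_j,r_t,g_t$ with $r_t(x,y)=0$ and
$$
\sum_{i=1}^nX_{n+i}\wedge X_i-\sum_{j=1}^hA_j\wedge B_j-\sum_tr_t\wedge g_t\in\mathcal J(\mathcal F).
$$
Evaluate polynomials on self-adjoint $k\times k$ matrices, and send $a\wedge b$ to the two-form $d\tr_k(a\,db)$. This is well defined and kills $\mathcal J(\mathcal F)$, because the one-forms $\tr_k(a\,db+b\,da)$ and $\tr_k(ab\,dc+bc\,da+ca\,db)$ are exact. For $0<\epsilon\le1$ put $f_t=r_t/\epsilon$. Taking real parts, we find that the standard symplectic form in the variables $z=X$ is
$$
\omega=\sum_{j=1}^h\operatorname{Re}\tr_k(dA_j\wedge dB_j)+\epsilon\sum_t\operatorname{Re}\tr_k(df_t\wedge dg_t).
$$
Thus $\omega=\Psi^*\sigma$ for $\Psi=(X,Y,(A_j),(B_j),(f_t),(g_t))$, where $\sigma$ has operator norm $1$ and at most $4hk^2$ singular values greater than $\epsilon$.

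If $\OO$ is small enough, then $|f_t|\le1$ on $\Gamma(\OO,k)$, so $|\Psi|$ is bounded there by a constant $\rho$ independent of $\epsilon$ and $k$. Theorem 3.1, with $N=nk^2$ and $s=2hk^2$, gives
$$
\vol\Gamma_x(\OO,k)\le(c\,\epsilon)^{k^2}v_{2nk^2}
$$
with $c$ independent of $\epsilon$ and $k$. For small $\epsilon$ this contradicts Lemma 6.1.\QED

\noindent{\bf Remark: } The lower bounds in this paper use matricial microstates, so they say nothing about algebras that are not Connes-embeddable. We have not determined whether $\bt_1(\M)=\infty$ forces $\delta_0(x:\M)>1$ for some $x$ when $\M$ is a Connes-embeddable factor, nor the values of $\bt_j(L(\F_n))$ for $j\ge2$.

\begin{thebibliography}{99}\small

\bibitem{1} V. Alekseev, On the first continuous $L^2$-cohomology of free group factors, preprint, 2013.

\bibitem{2} V. Alekseev and D. Kyed, Measure continuous derivations on von Neumann algebras and applications to $L^2$-cohomology, J. Operator Theory 73 (2015).

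\bibitem{3} S. K. Berberian, The maximal ring of quotients of a finite von Neumann algebra, Rocky Mountain J. Math. 12 (1982).

\bibitem{4} A. Connes and D. Shlyakhtenko, $L^2$-homology for von Neumann algebras, J. Reine Angew. Math. 586 (2005).

\bibitem{5} T. Fack and P. de la Harpe, Sommes de commutateurs dans les alg\`ebres de von Neumann finies continues, Ann. Inst. Fourier 30 (1980).

\bibitem{6} B. Hayes, D. Jekel and S. Kunnawalkam Elayavalli, Vanishing first cohomology and strong 1-boundedness for von Neumann algebras, J. Noncommut. Geom. 18 (2024).

\bibitem{7} L. H\"ormander, Fourier integral operators I, Acta Math. 127 (1971).

\bibitem{8} K. Jung, A free entropy dimension lemma, Pacific J. Math. 211 (2003).

\bibitem{9} K. Jung, The rank theorem and $L^2$-invariants in free entropy: global upper bounds, preprint, 2016.

\bibitem{10} A. S. Kechris, Classical Descriptive Set Theory, Springer, 1995.

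\bibitem{11} W. L\"uck, $L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory, Springer, 2002.

\bibitem{12} J. Milnor, On the Betti numbers of real varieties, Proc. Amer. Math. Soc. 15 (1964).

\bibitem{13} OpenAI, An isomorphism of the free group factors, preprint, September 2026, github.com/openai/math.

\bibitem{14} OpenAI, Relative generation and the generator problem for finite factors, preprint, September 2026, github.com/openai/math.

\bibitem{15} S. Popa and S. Vaes, Vanishing of the first continuous $L^2$-cohomology for II$_1$ factors, Int. Math. Res. Not. (2015), arXiv:1401.1186.

\bibitem{16} J. Shen, Type II$_1$ factors with a single generator, J. Operator Theory 62 (2009); arXiv preprint, November 2005.

\bibitem{17} D. Shlyakhtenko, On the isomorphism of semicircular algebras, arXiv:2610.19590.

\bibitem{18} A. Thom, $L^2$-cohomology for von Neumann algebras, Geom. Funct. Anal. 18 (2008).

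\bibitem{19} D. Voiculescu, The analogues of entropy and of Fisher's information measure in free probability theory III: the absence of Cartan subalgebras, Geom. Funct. Anal. 6 (1996).

\bibitem{20} D. Voiculescu, A strengthened asymptotic freeness result for random matrices with applications to free entropy, Int. Math. Res. Not. (1998).

\bibitem{21} Y. Yomdin, The geometry of critical and near-critical values of differentiable mappings, Math. Ann. 264 (1983).

\end{thebibliography}

\end{document}
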